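\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,float}
\floatstyle{ruled}
\newfloat{algorithm}{thp}{lop}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Ironing a Black Box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives a polynomial-time reduction from dominant-strategy mechanism design to algorithm design. Its inputs are samples from independent valuation distributions and black-box access to any allocation algorithm for a downward-closed environment. Its output is a mechanism that is exactly truthful in expectation and lowers no bidder's expected value by more than $\eps$. Valuations may be continuous and multi-dimensional. For fixed $\eps$ and fixed dimension, the number of calls to the algorithm is linear in the number of bidders. Earlier reductions of this generality achieve only Bayesian incentive compatibility. For single-parameter bidders drawn from any fixed distribution on $[1,H]$, we also obtain a multiplicative guarantee in polynomial time: every $\alpha$-approximation algorithm yields a truthful auction with an $\alpha-\eps$ fraction of the optimal revenue.
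\end{abstract}

\section{Introduction}

To run Myerson's optimal auction~\cite{Myerson81}, a seller must know the bidders' valuation distributions, and she must be able to solve her allocation problem exactly. The literature on learning auctions from samples, which follows Cole and Roughgarden~\cite{CR14}, removes the first requirement. In particular, Roughgarden and Schrijvers~\cite{RS16} showed how to iron an unknown irregular distribution from samples in polynomial time. They work in matroid and position environments, where a greedy algorithm is optimal. In this paper we remove the second requirement as well.

We consider $n$ bidders whose valuations are drawn independently from unknown distributions. The seller has samples from each distribution. She also has an algorithm $A$ that maps valuations to a feasible outcome. It could be an approximation algorithm, an integer programming solver with a time limit, or a heuristic with no guarantee. Her only knowledge of the feasibility constraint is that any bidder can be removed from a feasible outcome. She wants a \emph{truthful} mechanism that performs about as well as $A$. Throughout, truthful means that whatever the others bid, each bidder maximizes her expected utility, over the mechanism's coin flips, by bidding her valuation.

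Whether this can be done efficiently was left open by Chawla, Immorlica and Lucier~\cite{CIL12}, already for single-parameter bidders. Gergatsouli, Lucier and Tzamos~\cite{GLT19} conjectured that it cannot.

\subsection{Our Results}

Our main result (Theorem~\ref{thm:main}) is a positive answer for valuations of any fixed dimension $D$. With values scaled to $[0,1]$, it turns $A$ into an exactly truthful mechanism under which \emph{every} bidder's expected value is at least her expected value under $A$, minus $\eps$. For fixed $\eps$ and $D$, it makes $O(n)$ calls to $A$ and runs in polynomial time. We assume nothing about $A$ or about the shape of the distributions. This per-bidder additive guarantee is the one that Dughmi et al.~\cite{DHKN17} obtain for Bayesian incentive compatibility.

An additive loss is too coarse when few bidders win, and we give two remedies. First, if a factor $1-\eps$ may be lost, then for fixed $D$ the additive loss can be made inverse polynomial in time $n^{O(\eps^{-1}\log n)}$ (Theorem~\ref{thm:quasi}). Second, for single-parameter bidders with values in $[1,H]$, the same accuracy is possible in \emph{polynomial} time provided no short range of values has tiny positive probability (Theorem~\ref{thm:mult}). Every distribution that does not change with $n$ meets this condition, whether or not it is regular.

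For single-parameter bidders, all three results extend to revenue. An $\alpha$-approximation algorithm yields a truthful auction with nearly an $\alpha$ fraction of the optimal revenue. A Bayesian incentive compatible (BIC) auction yields a truthful one with nearly the same revenue.

Our running times are not polynomial in $1/\eps$, and the constant in the main result is doubly exponential in $D$. We also leave open whether a multiplicative guarantee is possible in polynomial time for \emph{all} distributions. So the conjecture of~\cite{GLT19} fails for additive loss and for fixed distributions on $[1,H]$, and what remains of it is a gap between polynomial and quasi-polynomial time.

Our approach has two parts. We first repair $A$ in rounds. In each round a random group of bidders exchange their bids for better ones, in a way that leaves the distribution of bids unchanged. Any remaining incentive problem turns into a gain in value, so few rounds are needed. The result is only approximately truthful, and only on average. We then perturb each bid by a small random shift. This brings the allocation so close to that of an exactly truthful menu that a rarely used side lottery can supply the difference.

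\subsection{Why Dominant Strategies Are Interesting}

In a BIC mechanism, honesty is optimal for a bidder who holds the right beliefs about the other bids. A seller who learns from samples does not know the distributions herself, and she has little reason to expect her bidders to know them. Presumably for this reason, the learning model of~\cite{CR14,RS16} asks for dominant strategies. The mechanisms in this paper are truthful for every outcome of the samples and even if the distributions change. Only their performance depends on the data.

Dominant strategies cost nothing when computation is unlimited. The VCG mechanism maximizes welfare, and in single-parameter environments every BIC mechanism has a dominant-strategy equivalent~\cite{MV10,GGKMS13}. These constructions optimize over all outcomes or over all bid profiles. Our results show that approximate versions are available to a seller who can only run an algorithm.

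\subsection{Why Dominant Strategies Are Hard}

For BIC it suffices to iron one allocation curve per bidder, namely her allocation averaged over the other bids. For dominant strategies there is a separate curve for every profile of the other bids. Two examples show the difficulty. In both, there are two bidders with values uniform on $\{1,2\}$.

\begin{example}[Ironing on Average Is Not Enough]
Let $A$ serve bidder~1 exactly when the two bids are equal, and never serve bidder~2. Bidder~1 wins with probability $1/2$ at either value, so her average curve needs no ironing. But against a bid of~1, she wins by bidding~1 and loses by bidding~2. Removing her from the outcome at $(1,1)$ restores monotonicity and loses a third of the welfare.
\end{example}

\begin{example}[Repairs Interfere]
Let $A$ serve bidder~1 only at $(1,1)$, and serve bidder~2 exactly when bidder~1 bids~2. Bidder~2's curves are constant. The natural repair for bidder~1 exchanges the outcomes at $(1,1)$ and $(2,1)$. Afterwards, against a bid of~1, bidder~2 wins by bidding~1 and loses by bidding~2.
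\end{example}

Each repair must evaluate the previously repaired algorithm at several inputs, so the cost grows exponentially with the number of repairs. Multi-dimensional valuations add another obstacle. Two almost identical valuations on opposite sides of a rounding boundary may receive very different bundles, and the incentive constraint between them must hold exactly.

\subsection{Related Work}

Roughgarden and Schrijvers~\cite{RS16} learn near-optimal auctions for i.i.d.\ bidders with an additive loss of order $\eps nH$. Gonczarowski and Nisan~\cite{GN17} extend this to non-identical bidders and to tractable single-parameter environments. They also treat some intractable ones, such as knapsack, under extra assumptions on the approximation algorithm. Guo, Huang and Zhang~\cite{GHZ19} give nearly tight sample bounds. Our Lemma~\ref{lem:virtual} is a variant of the revenue-curve argument of~\cite{RS16}.

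Hartline and Lucier~\cite{HL10} gave the first black-box reduction to BIC. It was extended to multi-dimensional valuations by Bei and Huang~\cite{BH11} and by Hartline, Kleinberg and Malekian~\cite{HKM11}, and made exact there by Dughmi et al.~\cite{DHKN17}. The idea of replacing a bid while preserving its distribution is due to~\cite{HL10}. The use of a matching or transportation problem to do so is due to~\cite{BH11,HKM11}. Gershkov et al.~\cite{GGKMS13} use rearrangements and a potential function to prove their equivalence theorem.

Reductions to dominant strategies are known for special classes. These include LP roundings~\cite{LS11}, fully polynomial approximation schemes~\cite{DR14}, and symmetric single-parameter problems~\cite{HWZ11}. For downward-closed single-parameter problems with values in $[1,H]$, Babaioff, Lavi and Pavlov~\cite{BLP09} lose a factor $O(\log H)$.

Chawla et al.~\cite{CIL12} rule out general reductions that preserve the worst-case approximation ratio; see also~\cite{PS14,Suk17}. In the Bayesian model, Gergatsouli et al.~\cite{GLT19} prove an exponential lower bound for maximal-in-distributional-range mechanisms, a subclass of truthful ones. They prove another for a single additive bidder with many goods, so some restriction on the dimension is necessary.

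We borrow three further tools. Barycentric spanners are due to Awerbuch and Kleinberg~\cite{AK04}. Section~\ref{sec:quasi} uses the low-degree algorithm of Linial, Mansour and Nisan~\cite{LMN93}. Our side lottery is in the spirit of Nissim, Smorodinsky and Tennenholtz~\cite{NST12}, who restore exact truthfulness by occasionally running a second mechanism.

\subsection{Organization}

Section~\ref{sec:prelim} gives the model and the basic repair step. Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:quasi} obtains a small additive loss in quasi-polynomial time. Section~\ref{sec:single} treats revenue and multiplicative guarantees for single-parameter bidders.

\section{Preliminaries}\label{sec:prelim}

\subsection{Environments and Mechanisms}

An outcome gives each bidder a \emph{bundle}, possibly the empty bundle $\emptyset$. The environment is \emph{downward-closed}: a feasible outcome stays feasible when any bundle is replaced by $\emptyset$.

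Valuations have \emph{dimension} $D$ if each bidder $i$ has a known map $\phi_i$ from bundles to $\R^D$, with $\phi_i(\emptyset)=0$, and her possible valuations are the functions $b\mapsto\theta\cdot\phi_i(b)$ that take values in $[0,1]$. Single-parameter bidders have $D=1$. Other examples are additive valuations over $D$ goods, arbitrary valuations over $D$ bundles, and any list of $D$ valuations over arbitrarily many bundles.

Bidder $i$'s valuation is drawn independently from $F_i$. For an algorithm or mechanism $A$, let $W_i(A)$ be her expected value for her bundle. A randomized algorithm takes its random bits as an input. We count an arithmetic operation, a random draw, an evaluation of $\phi_i$ and a call to $A$ as one step each. All our mechanisms make nonnegative charges, and never charge a truthful bidder more than her value for the bundle she receives. Performance guarantees hold in expectation over the samples and the coin flips.

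\subsection{Lines and the Swapping Trick}

Most of the work takes place in a \emph{finite instance}. Here bidder $i$ has a \emph{signal} $s_i$ in a set $S_i\subseteq[0,2]^D$ of size at most $K$. Signals are independent with known distributions $\nu_i$, and every signal has probability at least $\kappa$. Each bundle $b$ has a \emph{coefficient vector} $a_i(b)\in[-1,1]^D$, with $a_i(\emptyset)=0$. For an algorithm $B$ that maps signal profiles to outcomes, let
\[
w_i(B)=\E_{s\sim\nu}\big[s_i\cdot a_i(B(s)_i)\big]\in[-2D,2D].
\]

A \emph{line} of bidder $i$ is a function $x:S_i\to\R^D$. We write $\|x\|$ for the largest absolute value of any coordinate of any $x(t)$. A \emph{coupling} is a distribution $\Pi$ on $S_i\times S_i$ with both marginals equal to $\nu_i$. Define
\[
\langle\Pi,x\rangle=\sum_{t,s}\Pi(t,s)\,(t-s)\cdot x(s),\qquad g_i(x)=\max_\Pi\,\langle\Pi,x\rangle .
\]
The \emph{gain} $g_i(x)$ is the most that the bidder can add to her expected value by misreporting without changing the distribution of her report. It is found by solving a transportation problem. The function $g_i$ is nonnegative, convex and positively homogeneous. Also $|\langle\Pi,x\rangle-\langle\Pi,x'\rangle|\le 2D\|x-x'\|$. Hence
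\begin{equation}\label{eq:lip}
|g_i(x)-g_i(x')|\le 2D\|x-x'\|,\qquad
\langle\wh\Pi,x\rangle\ge g_i(x)-4D\|x-\wh x\|\ \text{ if $\wh\Pi$ attains } g_i(\wh x).
\end{equation}

For a set $R$ of bidders and $i\in R$, let $x_i^R(t)$ be the expected coefficient vector of $i$'s bundle under $B$ in the following experiment. Bidder $i$ submits $t$, the rest of $R$ submit fresh signals, and the bidders outside $R$ submit $s_{-R}$.

\begin{prop}[Swapping Trick]\label{prop:swap}
Suppose couplings $(\Pi_i)_{i\in R}$ are chosen using only $s_{-R}$ and independent coins. Let $B'$ replace each $s_i$ with $i\in R$, independently, by $s_i'$ with probability $\Pi_i(s_i,s_i')/\nu_i(s_i)$, and then run $B$. Then $w_j(B')=w_j(B)$ for $j\notin R$, and $w_i(B')=w_i(B)+\E\langle\Pi_i,x_i^R\rangle$ for $i\in R$.
\end{prop}
\begin{proof}
Condition on $s_{-R}$ and the couplings. The pairs $(s_i,s_i')$ for $i\in R$ are independent with laws $\Pi_i$. So $s'_R$ has the same law as $s_R$, which proves the first claim. Bidder $i\in R$ gets $\sum_{t,s}\Pi_i(t,s)\,t\cdot x_i^R(s)$ under $B'$ and $\sum_s\nu_i(s)\,s\cdot x_i^R(s)$ under $B$. The difference is $\langle\Pi_i,x_i^R\rangle$.
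\end{proof}

\subsection{Notation}

Fix a noise rate $\eps$. A \emph{noisy copy} of a profile replaces each signal, independently with probability $\eps$, by a fresh one. The \emph{smoothed line} $\wt x_i(\,\cdot\,;s_{-i})$ of $B$ gives $i$'s expected coefficient vector when the others submit a noisy copy of $s_{-i}$. The \emph{violation} of $B$ is
\[
\viol_i(B)=\E_{s_{-i}\sim\nu_{-i}}\big[g_i(\wt x_i(\,\cdot\,;s_{-i}))\big].
\]
We often use the following consequence of Jensen's inequality: if each of $k$ random variables has second moment at most $\rho$, then their largest absolute value has expectation at most $\sqrt{k\rho}$.

\section{Additive Loss for Multi-Dimensional Valuations}\label{sec:main}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\eps,\gamma\in(0,1/2]$. There is $K=(D/\gamma)^{O(D)}$ such that the following holds in every downward-closed environment with $D$-dimensional valuations. From $O(n^2K/\gamma^2)$ samples of each $F_i$ and black-box access to $A$, one can construct a mechanism $\M$ that is always feasible and truthful and satisfies
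\[
\E[W_i(\M)]\ \ge\ (1-\eps)\,W_i(A)-\gamma\qquad\text{for every bidder } i.
\]
Constructing and running $\M$ takes $n\cdot2^{\poly(K/\eps)}$ calls to $A$ and $\poly(n)\cdot 2^{\poly(K/\eps)}$ other steps.
\end{theorem}

We assume that $1/\gamma$ is an integer and prove the theorem with additive loss $16D\gamma$. Rescaling $\gamma$ then gives the statement. The parameters are
\begin{gather*}
L=D/\gamma,\qquad \sigma=1/L,\qquad h=\frac{\sigma\gamma}{8L},\qquad \delta=\frac{h\gamma}{12DL},\qquad S=\{0,\delta,2\delta,\dots,2\}^D,\\
K=|S|,\qquad \kappa=\gamma/K,\qquad \eta=D\delta,\qquad \beta=\gamma\kappa\eta .
\end{gather*}
The ratios $1/\sigma$, $\sigma/h$ and $h/\delta$ are integers, and $1/\beta\le\poly(K)$. The proof has four steps.
\begin{itemize}
\item (Lemmas~\ref{lem:cover} and~\ref{lem:finite}) We pass from valuations to a finite instance.
\item (Lemmas~\ref{lem:round} and~\ref{lem:iron}) We reduce every bidder's violation to $\beta$ in a number of rounds that does not depend on $n$.
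\item (Lemma~\ref{lem:exact}) We show that a line with small gain, averaged over a random shift, is uniformly close to an exactly truthful rule.
\item (Lemma~\ref{lem:truthful}) We supply the difference with a side lottery.
\end{itemize}

\subsection{From Samples to a Finite Instance}

Run $A$ on $L$ independent sample profiles, obtaining outcomes $o^1,\dots,o^L$. For each bidder $i$, choose from $\phi_i(o_i^1),\dots,\phi_i(o_i^L)$ a basis of their span that has maximum volume. Call the corresponding bundles $b_{i1},b_{i2},\dots$ her \emph{reference bundles}. We write as if there were exactly $D$ of them. If there are fewer, we work in a smaller dimension for this bidder and all bounds still hold.

A bundle $b$ is \emph{covered} if $\phi_i(b)=\sum_j a_j\phi_i(b_{ij})$ for some $a\in[-1,1]^D$. In that case we set $a_i(b)=a$. Let $\tau_i\in[0,1]^D$ list the bidder's values for her reference bundles. Her value for a covered bundle $b$ is then $\tau_i\cdot a_i(b)$. Our mechanism allocates only covered bundles.

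\begin{lemma}\label{lem:cover}
The bundle that $A$ gives bidder $i$ on a fresh profile is uncovered with probability at most $\gamma$, over that profile and the $L$ earlier ones.
\end{lemma}
\begin{proof}
Consider the $L+1$ i.i.d.\ vectors $\phi_i(\cdot)$. Call one \emph{essential} if deleting it lowers their rank, or keeps the rank and lowers the maximum volume of a basis. An essential vector lies in every maximum-volume basis, so there are at most $D$ of them. Suppose the last vector is uncovered. Then it is outside the span of the others, or it has a coefficient with $|a_j|>1$. In the latter case, putting it in place of the $j$th basis vector multiplies the volume by $|a_j|$. Either way it is essential. By symmetry this has probability at most $D/(L+1)\le\gamma$.
\end{proof}

A \emph{shift} $\xi$ is a uniformly random point of $\{0,\delta,\dots,\sigma-\delta\}^D$. Let $\lfloor\tau\rfloor$ denote $\tau$ with each coordinate rounded down to a multiple of $\delta$. With probability $1-\gamma$, bidder $i$'s signal is $s_i=\lfloor\tau_i\rfloor+\xi_i$, so that $\|s_i-\tau_i\|_\infty\le\sigma$. Otherwise she is \emph{blank}, and her signal is a uniformly random point of $S$.

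Draw $m=\lceil n^2K/\gamma^2\rceil$ further samples from each $F_i$. Let $\nu_i$ be the law of the signal when the valuation is uniform over these samples. Then $\nu_i(s)\ge\kappa$ for all $s\in S$, so we have a finite instance. Define an algorithm $A_0$ on signals as follows. For each $i$, it draws one of the $m$ samples from its conditional law given $s_i$. It runs $A$ on these samples and replaces uncovered bundles by $\emptyset$.

\begin{lemma}\label{lem:finite}
We have $\E[w_i(A_0)]\ge W_i(A)-5D\gamma$. The expected total variation distance between $\nu$ and the true law of the signal profile is at most $\gamma/2$.
\end{lemma}
\begin{proof}
Averaged over the samples, the profile that $A_0$ passes to $A$ has law $F_1\times\dots\times F_n$. Dropping uncovered bundles costs at most $\gamma$ by Lemma~\ref{lem:cover}. Using $s_i$ in place of $\tau_i$ costs at most $D\sigma=\gamma$ when $i$ is not blank. It costs at most $3D$ when she is blank, which has probability $\gamma$. This proves the first claim.

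The empirical law of $\lfloor\tau_i\rfloor$ is within expected distance $\frac12\sqrt{K/m}$ of its true law. Adding shifts and blanks does not increase the distance. Summing over the bidders proves the second claim.
\end{proof}

\subsection{Ironing in a Constant Number of Rounds}

Algorithm~\ref{alg:round} is one round of repair. It applies to any finite instance.

\begin{algorithm}[t]
\begin{enumerate}
\item Put each bidder in $R$ independently with probability $\eps$.
\item Draw profiles $z^1,\dots,z^N$ that equal $s$ outside $R$ and are fresh on $R$. Run $B$ on each.
\item For $i\in R$, let $\wh x_i(t)=\frac{1}{N\nu_i(t)}\sum_{r:\,z_i^r=t}a_i(B(z^r)_i)$, and let $\Pi_i$ attain $g_i(\wh x_i)$.
\item Replace the signals in $R$ as in Proposition~\ref{prop:swap}, and return the outcome of $B$.
\end{enumerate}
\caption{The repaired algorithm $B'$ on input $s$.}\label{alg:round}
\end{algorithm}

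\begin{lemma}\label{lem:round}
Let $\zeta=\sqrt{KD/(\kappa N)}$. For every bidder $i$,
\[
w_i(B')\ \ge\ w_i(B)+\eps\,\big(\viol_i(B)-4D\zeta\big).
\]
\end{lemma}
\begin{proof}
Given $R$, the couplings depend only on $s_{-R}$ and independent coins, so Proposition~\ref{prop:swap} applies. Each entry of $\wh x_i$ is an unbiased estimate of the same entry of $x_i^R$, with variance at most $1/(\kappa N)$. Hence $\E\|\wh x_i-x_i^R\|\le\zeta$. By~\eqref{eq:lip},
\[
w_i(B')-w_i(B)\ \ge\ \eps\,\big(\E[g_i(x_i^R)\mid i\in R]-4D\zeta\big).
\]
For fixed $s_{-i}$, the average of $x_i^R$ over $R$, given $i\in R$, is the smoothed line $\wt x_i(\,\cdot\,;s_{-i})$. The claim follows from the convexity of $g_i$.
\end{proof}

A round may damage the lines repaired by earlier rounds. It cannot undo their gains in value, and this is what bounds the number of rounds.

\begin{lemma}\label{lem:iron}
There is a randomly chosen algorithm $A^*$ such that, for every $i$,
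\[
\E[\viol_i(A^*)]\le\beta\qquad\text{and}\qquad\E[w_i(A^*)]\ge w_i(A_0)-\beta .
\]
It returns an outcome of $A_0$ after $2^{\poly(K/\eps)}$ calls to $A_0$.
\end{lemma}
\begin{proof}
Let $T=\lceil 8D/(\eps\beta)\rceil$, and choose $N=\poly(K/\eps)$ so that $\zeta\le\beta/(8DT)$. Let $B_0=A_0$ and $B_{t+1}=B_t'$. Let $A^*=B_t$ for a uniformly random $t\in\{0,\dots,T-1\}$. Sum Lemma~\ref{lem:round} over $t$. Since $w_i$ lies in an interval of length $4D$,
\[
\frac1T\sum_{t<T}\viol_i(B_t)\ \le\ \frac{4D}{\eps T}+4D\zeta\ \le\ \beta .
\]
Violations are nonnegative, so $w_i(B_t)\ge w_i(A_0)-4D\zeta T\ge w_i(A_0)-\beta$ for all $t\le T$. Finally, $B_t$ makes $(N+1)^t$ calls to $A_0$.
\end{proof}

\subsection{From Small Gain to Exact Truthfulness}

A rule that maps a reported $\tau$ to an expected coefficient vector can be made truthful if it is a subgradient of a convex function. For a line $x$, let
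\[
\bar x(\tau)=\E_\xi\big[x(\lfloor\tau\rfloor+\xi)\big].
\]
This is what a bidder who reports $\tau$ receives from the line when she is not blank.

\begin{lemma}\label{lem:exact}
Let $x:S\to[-1,1]^D$ satisfy $g_i(x)\le\kappa\eta$. There are a convex function $U^*$ on $\R^D$ and subgradients $y(\tau)$ of $U^*$ at $\tau$, both computable in $\poly(K)$ steps, such that
\[
\|y(\tau)-\bar x(\tau)\|_\infty\le\frac{\gamma}{2L}\qquad\text{for all }\tau\in[0,1]^D .
\]
\end{lemma}
\begin{proof}
By duality for the transportation problem, there are prices $p:S\to\R$ such that the function $U(t)=\max_{s\in S}\{t\cdot x(s)-p(s)\}$ satisfies
\[
\sum_{s\in S}\nu_i(s)\,\big[U(s)-(s\cdot x(s)-p(s))\big]=g_i(x).
\]
Each bracket is nonnegative and $\nu_i(s)\ge\kappa$, so each bracket is at most $\eta$. Therefore
\begin{equation}\label{eq:subgrad}
U(t)\ \ge\ U(s)-\eta+(t-s)\cdot x(s)\qquad\text{for all } s\in S,\ t\in\R^D .
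\end{equation}
The function $U$ is convex on $\R^D$ and $D$-Lipschitz in the maximum norm. Let $x^\circ(t)=x(s)$ for an $s$ that attains $U(t)$. This is a subgradient of $U$ at $t$. Put
\[
U^*(\tau)=\E_\xi[U(\tau+\xi)],\qquad y(\tau)=\E_\xi[x^\circ(\tau+\xi)].
\]
Then $U^*$ is convex and $y(\tau)$ is a subgradient of it at $\tau$.

Fix a coordinate $j$ with unit vector $e$. Let $\Delta(t)=(U(t+he)-U(t))/h$, which lies in $[-1,1]$. Convexity and~\eqref{eq:subgrad} give, respectively,
\[
\Delta(t-he)\le x_j^\circ(t)\le\Delta(t),\qquad
\Delta(s-he)-\frac\eta h\le x_j(s)\le\Delta(s)+\frac\eta h .
\]
Take $t=\tau+\xi$ and $s=\lfloor\tau\rfloor+\xi$. Since $\|s-t\|_\infty\le\delta$, replacing $s$ by $t$ inside $\Delta$ changes it by at most $2D\delta/h$. Now average over $\xi$. We find that $y_j(\tau)$ lies in the interval
\[
\big[\,\E\Delta(\tau+\xi-he),\ \E\Delta(\tau+\xi)\,\big],
\]
and that $\bar x_j(\tau)$ lies within $(2D\delta+\eta)/h$ of it. The laws of $\xi$ and $\xi-he$ are at total variation distance $h/\sigma$, so the interval has length at most $2h/\sigma$. Thus
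\[
|y_j(\tau)-\bar x_j(\tau)|\ \le\ \frac{2h}{\sigma}+\frac{3D\delta}{h}\ =\ \frac{\gamma}{4L}+\frac{\gamma}{4L}.\qedhere
\]
\end{proof}

\subsection{The Mechanism}

Exact truthfulness requires lines that we can compute exactly. So we draw $M=\lceil4D^3K/\beta^2\rceil$ independent \emph{seeds} before seeing the bids. Seed $r$ consists of a set $R_r$ that contains each bidder independently with probability $\eps$, fresh signals from $\nu$ for the members of $R_r$, and random bits for $A^*$. To define the outcome $O^r(s)$, substitute the fresh signals into $s$, run $A^*$, and give $\emptyset$ to the members of $R_r$. The mechanism is Algorithm~\ref{alg:mech}.

\begin{algorithm}[t]
\begin{enumerate}
\item From each bid compute $\tau_i$ and draw a signal $s_i$.
\item For each $i$, compute the line $x_i(t)=\frac1M\sum_r a_i(O^r(t,s_{-i})_i)$ for $t\in S$. Bidder $i$ \emph{passes} if $g_i(x_i)\le\kappa\eta$. She is \emph{admitted} if she passes and is not blank. Other bidders receive $\emptyset$ and pay nothing.
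\item For each admitted $i$, apply Lemma~\ref{lem:exact} to $x_i$ to get $U_i^*$ and $y_i$. Set
\[
\pi_i=\tfrac12\one+\tfrac{(1-\gamma)L}{\gamma}\big(y_i(\tau_i)-\bar x_i(\tau_i)\big).
\]
\item \emph{Main lottery.} With probability $1-\gamma$, choose $r$ uniformly and give the admitted bidders their bundles in $O^r(s)$.
\item \emph{Side lottery.} Otherwise choose $l\in\{1,\dots,L\}$ uniformly. An admitted bidder $i$ whose reference bundle $b_{ij}$ was taken from $o^l$ receives it with probability $\pi_{ij}$. All others receive $\emptyset$.
\item Charge the payments described in the proof of Lemma~\ref{lem:truthful}.
\end{enumerate}
\caption{The mechanism $\M$.}\label{alg:mech}
\end{algorithm}

\begin{lemma}\label{lem:truthful}
For all samples and seeds, $\M$ is feasible and truthful. Its charges are nonnegative and never exceed a truthful bidder's value for her bundle.
\end{lemma}
\begin{proof}
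Lemma~\ref{lem:exact} gives $\pi_i\in[0,1]^D$, so the side lottery is well defined. Every outcome of $\M$ is an outcome of $A$ with some bundles removed, so it is feasible.

Fix a bidder $i$, the others' signals, and whether $i$ is blank. None of these depends on her bid. Together they determine her line and whether she is admitted. If she is not admitted, her bid is irrelevant. If she is admitted and reports $\tau$, then her expected coefficient vector, over her own shift and the two lotteries, is
\[
z(\tau)=(1-\gamma)\,\bar x_i(\tau)+\frac\gamma L\,\pi_i=(1-\gamma)\,y_i(\tau)+\frac{\gamma}{2L}\one .
\]
This is a subgradient of the convex function $\Phi(\tau)=(1-\gamma)U_i^*(\tau)+\frac\gamma{2L}\,\tau\cdot\one$. Let her expected payment be
\[
P(\tau)=\tau\cdot z(\tau)-\Phi(\tau)+\Phi(0).
\]
If her true vector is $\tau$ and she reports $\tau'$, her expected utility is
\[
\Phi(\tau')+(\tau-\tau')\cdot z(\tau')-\Phi(0)\ \le\ \Phi(\tau)-\Phi(0),
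\]
with equality when $\tau'=\tau$. So $\M$ is truthful.

The subgradient inequality at $\tau$ gives $P(\tau)\ge0$. At $0$ it gives $\Phi(\tau)-\Phi(0)\ge\tau\cdot z(0)$. The right side is her value for a lottery over bundles, so it is nonnegative. Hence $P(\tau)\le\tau\cdot z(\tau)$. We collect $P(\tau)$ by charging the fraction $P(\tau)/(\tau\cdot z(\tau))$ of her reported value for the bundle she receives, and nothing if the denominator is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I$ be the indicator that bidder $i$ passes. We count only her value from the main lottery. Her value $\tau_i\cdot x_i(s_i)$ lies in $[0,1]$, so the factor $1-\gamma$ costs at most $\gamma$. Replacing $\tau_i$ by $s_i$ costs at most $\gamma$ when she is not blank, and including the blank case costs at most $2D\gamma$. So
\[
W_i(\M)\ \ge\ \E\big[I\,s_i\cdot x_i(s_i)\big]-2\gamma-2D\gamma .
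\]
The quantity in brackets is a function of the signal profile with values in $[-2D,2D]$. By Lemma~\ref{lem:finite}, taking $s\sim\nu$ changes its expectation by at most $2D\gamma$ on average. From now on let $s\sim\nu$.

Averaged over the seeds, $x_i$ equals $(1-\eps)\wt x_i(\,\cdot\,;s_{-i})$, where $\wt x_i$ is the smoothed line of $A^*$. A noisy copy of $s_{-i}$ has law $\nu_{-i}$, so
\[
\E[s_i\cdot x_i(s_i)]=(1-\eps)\,\E[w_i(A^*)].
\]
Each entry of $x_i$ has variance at most $1/M$ over the seeds. By~\eqref{eq:lip} and Lemma~\ref{lem:iron},
\[
\E[g_i(x_i)]\le\E[\viol_i(A^*)]+2D\sqrt{KD/M}\le2\beta .
\]
Markov's inequality gives $\Pr[I=0]\le2\beta/(\kappa\eta)=2\gamma$. So the factor $I$ costs at most $4D\gamma$. Using Lemmas~\ref{lem:finite} and~\ref{lem:iron} and $\beta\le\gamma$,
\[
\E[W_i(\M)]\ \ge\ (1-\eps)\big(W_i(A)-5D\gamma-\beta\big)-2\gamma-8D\gamma\ \ge\ (1-\eps)W_i(A)-16D\gamma .
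\]
The mechanism evaluates $A^*$ at most $nKM$ times, which gives the bounds on calls and time.
\end{proof}

The reduction only ever runs $A$ on profiles of samples. A sample may therefore carry extra data that $A$ reads, such as the value behind a virtual value. We use this in Section~\ref{sec:single}.

\section{Small Additive Loss in Quasi-Polynomial Time}\label{sec:quasi}

Algorithm~\ref{alg:round} is expensive when $\gamma$ is small, because each round calls the previous one many times. We can instead learn the smoothed lines in advance. Each round then makes a single call.

\begin{theorem}\label{thm:quasi}
Theorem~\ref{thm:main} also holds with the number of calls and steps bounded by $(nK)^{O(\eps^{-1}\log K)}$. For fixed $D$ and $\gamma=1/\poly(n)$, this is $n^{O(\eps^{-1}\log n)}$.
\end{theorem}
\begin{proof}
It suffices to construct the algorithm $A^*$ of Lemma~\ref{lem:iron} within this bound. Let
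\[
T_0=\Big\lceil\frac{8D}{\beta}\Big\rceil,\quad \zeta=\frac{\beta}{8DT_0},\quad d=\Big\lceil\frac1\eps\ln\frac{2KD}\zeta\Big\rceil,\quad N=\Big\lceil\frac{2KD(nK)^d}{\zeta^2}\Big\rceil .
\]
Then $d=O(\eps^{-1}\log K)$.

\emph{Learning a smoothed line.} Fix an algorithm $B$, a bidder $i$, a signal $t$ and a coordinate. Let $f(s_{-i})$ be the expectation of that coordinate of $a_i(B(t,s_{-i})_i)$. Draw $z^1,\dots,z^N$ from $\nu_{-i}$, and let $Y_r\in[-1,1]$ be the value of the coordinate in one run of $B$ on $(t,z^r)$. Define
\[
\wh f(z)=\frac1N\sum_{r=1}^N Y_r\sum_{J\not\ni i,\ |J|\le d}(1-\eps)^{|J|}\prod_{j\in J}\Big(\frac{\one[z_j=z_j^r]}{\nu_j(z_j)}-1\Big).
\]
For each $j$, take an orthonormal basis of $L^2(\nu_j)$ that contains the constant~$1$, and use the product basis for $\nu_{-i}$. Passing to a noisy copy multiplies a basis function that depends on $k$ coordinates by $(1-\eps)^k$. The $j$th factor above is the sum of $\chi(z_j)\chi(z_j^r)$ over the nonconstant basis functions $\chi$. So $\wh f$ estimates each coefficient of degree at most $d$ of the smoothed $f$ without bias and with variance at most $1/N$. There are at most $(nK)^d$ such coefficients. The remaining coefficients have total squared weight at most $(1-\eps)^{2d}$.

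Doing this for all $KD$ entries gives an explicit function $\wh x_i$. For $z\sim\nu_{-i}$ it satisfies
\[
\E\big\|\wh x_i(\,\cdot\,;z)-\wt x_i(\,\cdot\,;z)\big\|\ \le\ \sqrt{KD\big((1-\eps)^{2d}+(nK)^d/N\big)}\ \le\ \zeta .
\]

\emph{One round.} Choose $i$ uniformly at random and learn $\wh x_i$ for $B$. On input $s$, the new algorithm $B'$ draws a noisy copy $z$ of $s_{-i}$. It finds a coupling $\Pi_z$ that attains $g_i(\wh x_i(\,\cdot\,;z))$ and applies Proposition~\ref{prop:swap} with $R=\{i\}$. The other bidders' values do not change. The pair $(s_{-i},z)$ has the same law as $(z,s_{-i})$, so the expected change in $w_i$ is
\[
\E\big\langle\Pi_z,x_i^{\{i\}}\big\rangle=\E\big\langle\Pi_z,\wt x_i(\,\cdot\,;z)\big\rangle\ \ge\ \viol_i(B)-4D\zeta ,
\]
by~\eqref{eq:lip}. Hence for every bidder $i$, the round raises $w_i$ in expectation by at least $(\viol_i(B)-4D\zeta)/n$.

\emph{Iterating.} Starting from $A_0$, perform a number of rounds that is uniform on $\{0,\dots,nT_0-1\}$, and call the result $A^*$. Summing over rounds as in Lemma~\ref{lem:iron} gives
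\[
\E[\viol_i(A^*)]\le\frac{4D}{T_0}+4D\zeta\le\beta,\qquad \E[w_i(A^*)]\ge w_i(A_0)-4D\zeta T_0\ge w_i(A_0)-\beta .
\]
Each algorithm in the sequence performs at most $nT_0$ swaps, each computed from a stored polynomial, and then calls $A_0$ once. Learning and evaluation therefore take $(nK)^{O(d)}$ steps in total.
\end{proof}

\section{Single-Parameter Environments}\label{sec:single}

Now each bidder either wins or loses, and her value for winning lies in $[0,H]$. Let $\OPT$ be the largest expected revenue of a BIC and interim individually rational auction. We consider three settings, each with an objective and a benchmark.
\begin{enumerate}
\item[(i)] $A$ is any algorithm. The objective is welfare, and the benchmark is the expected welfare of $A$.
\item[(ii)] $A$ is the allocation rule of a BIC and interim individually rational auction. The objective is revenue, and the benchmark is that auction's expected revenue.
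\item[(iii)] For all nonnegative weights, $A$ returns a feasible set whose expected weight is at least $\alpha$ times the maximum. The objective is revenue, and the benchmark is $\alpha\cdot\OPT$.
\end{enumerate}

\subsection{Revenue from Samples}

\begin{theorem}\label{thm:revenue}
In each of the three settings, one can learn from $\poly(n/\gamma)$ samples a truthful auction whose expected objective is at least $1-\eps$ times the benchmark, minus $\gamma nH$. The running time can be taken to be either $\poly(n)\cdot2^{\poly(1/(\eps\gamma))}$ or $(n/\gamma)^{O(\eps^{-1}\log(1/\gamma))}$.
\end{theorem}

In the proofs we divide all values by $H$. We use Myerson's characterization~\cite{Myerson81} in the following form. In a BIC and interim individually rational auction, a bidder's winning probability, as a function of her value, is a mixture of indicators of upper intervals $[p,1]$ or $(p,1]$. The mixture has total weight at most~1. Her expected payment is at most the same mixture of the quantities $p\cdot\Pr[\text{her value is in the interval}]$. If all values are at least $1/H$, then every $p$ can be taken to be at least $1/H$. Conversely, if her winning probability is nondecreasing for all bids of the others, then charging these amounts for each such profile is truthful.

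Fix a positive integer $G$. A \emph{cell} is an interval $[k/G,(k+1)/G)$ with $0\le k\le G$. Let $X_i$ be the indicator that $i$ wins.

\begin{lemma}\label{lem:virtual}
From $m$ samples of $F_i$ one can compute a nondecreasing function $\psi_i:[0,1]\to\{0,1/G,\dots,1\}$ that is constant on cells. It has the following properties, for a random variable $\lambda_i$ with $\E\lambda_i\le2/\sqrt m$.
\begin{enumerate}
\item[(a)] In a BIC and interim individually rational auction, $i$'s expected payment $P_i$ satisfies $P_i\le\E[\psi_iX_i]+2/G+2\lambda_i$. If values are at least $1/H$ and $G\ge H/\eps$, then $(1-2\eps)P_i\le\E[\psi_iX_i]+2\lambda_i$.
\item[(b)] Suppose that for all bids of the others, $i$'s winning probability is a nondecreasing function of $\psi_i(v_i)$ that vanishes at~$0$. Then Myerson's payments have expectation at least $\E[\psi_iX_i]-2\lambda_i$.
\end{enumerate}
\end{lemma}
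\begin{proof}
We drop the index $i$. Let $Q(a)=\Pr[v\ge a]$, let $\wh Q$ be its empirical version, and let $\lambda=\sup_a|Q(a)-\wh Q(a)|$. The DKW inequality $\Pr[\lambda>u]\le2e^{-2mu^2}$~\cite{Massart90} gives $\E\lambda\le2/\sqrt m$.

Let $\wh R$ be the least concave nondecreasing function on $[0,1]$ that lies above the origin and above the points $(\wh Q(a),a\wh Q(a))$ for $a\in\{0,1/G,\dots,1\}$. Its increasing segments have slopes $1\ge c_1>c_2>\dots>0$. They end at points $(q_l,a_lq_l)$ with $q_l=\wh Q(a_l)$ and $a_1>a_2>\cdots$. Let $\varphi(v)=c_l$ for the smallest $l$ with $v\ge a_l$, and let $\varphi(v)=0$ if there is none. Let $\psi$ be $\varphi$ rounded down to a multiple of $1/G$.

For an upper interval $Z$ of true probability $q$, we have
\[
\wh R(q)=\int_0^1\min\{q,\wh\Pr[\varphi>c]\}\,dc,\qquad \E[\varphi\one_Z]=\int_0^1\min\{q,\Pr[\varphi>c]\}\,dc ,
\]
where $\wh\Pr$ is empirical probability. The two integrands differ by at most $\lambda$.

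For (a), let $Z$ have left endpoint $p$, and let $a$ be $p$ rounded down to the grid. Then $q\le\wh Q(a)+\lambda$. By concavity $\wh R(q)\ge a\min\{q,\wh Q(a)\}$. Hence
\[
pq\ \le\ aq+\frac qG\ \le\ \wh R(q)+\lambda+\frac qG\ \le\ \E[\psi\one_Z]+\frac{2q}G+2\lambda .
\]
If $p\ge1/H$ and $G\ge H/\eps$, then $2q/G\le2\eps pq$. Taking the mixture proves (a).

For (b), the winning probability is a mixture of indicators of sets $Z=[a_l,1]$. For such a set, the same two integrals show that $\E[\varphi\one_Z]\le\wh R(q_l)+\lambda$. So
\[
a_lQ(a_l)\ \ge\ \wh R(q_l)-\lambda\ \ge\ \E[\psi\one_Z]-2\lambda .\qedhere
\]
\end{proof}

In settings (ii) and (iii), let $\psi_i$ be as in the lemma. In setting (i), let $\psi_i(v)$ be $v$ rounded down to a multiple of $1/G$. In setting (iii), we run $A$ on the weights $\psi_i(v_i)$. Call $\E\sum_i\psi_iX_i$ the \emph{weighted welfare} of a rule, and let $\omega$ be the weighted welfare of $A$. Let $\Lambda=2\sum_i\lambda_i$. In all three settings,
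\begin{equation}\label{eq:bench}
\omega\ge\text{benchmark}-\frac{2n}G-\Lambda,\qquad\text{and}\qquad \omega\ge(1-2\eps)\,\text{benchmark}-\Lambda
\end{equation}
where the second bound assumes that values are at least $1/H$ and $G\ge H/\eps$. This is immediate in (i), and it is Lemma~\ref{lem:virtual}(a) in (ii). In (iii), $\omega$ is at least $\alpha$ times the weighted welfare of any auction, and we apply Lemma~\ref{lem:virtual}(a) to an optimal one.

Conversely, consider any rule in which each bidder's winning probability is a nondecreasing function of $\psi_i(v_i)$ for all bids of the others. Remove the winners with $\psi_i=0$ and charge Myerson's payments. The result is truthful. By Lemma~\ref{lem:virtual}(b), its objective is at least its weighted welfare minus $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:revenue}]
Take $G=\lceil1/\gamma\rceil$ and $m=G^2$, so that $\E\Lambda=O(\gamma n)$. Apply Theorem~\ref{thm:main} or Theorem~\ref{thm:quasi} with $D=1$, using fresh samples and treating $\psi_i(v_i)$ as bidder $i$'s value. The resulting rule has expected weighted welfare at least $(1-\eps)\omega-\gamma n$.

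Bidder $i$'s winning probability is the explicit function $z$ from the proof of Lemma~\ref{lem:truthful}, or zero. It is a subgradient of a convex function of one variable, so it is nondecreasing in $\psi_i(v_i)$. Myerson's payments can be computed from its $G+1$ values. Now apply~\eqref{eq:bench} and the paragraph that follows it, and rescale $\gamma$.
\end{proof}

\subsection{Multiplicative Loss in Polynomial Time}

The last theorem needs no assumption on how many bidders win. Its additive term does not carry a factor $n$, and it can be made inverse polynomial in polynomial time.

\begin{theorem}\label{thm:mult}
Let values lie in $[1,H]$, let $\eps,\gamma\in(0,1/4]$, and let $G=\lceil H/\eps\rceil$. Suppose that under every $F_i$, each interval $[kH/G,(k+1)H/G)$ has probability either zero or at least $\kappa$. In each of the three settings, one can learn and run, in time $(n/\gamma)^{\poly(H/(\eps\kappa))}$, a truthful auction whose expected objective is at least $1-4\eps$ times the benchmark, minus $\gamma H$.
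\end{theorem}

If the $F_i$ all come from a fixed finite family of distributions on $[1,H]$, then $\kappa$ can be taken to be a constant that depends only on the family and on $\eps$.

\begin{proof}
Let $T=\lceil2GH/(\eps^2\kappa)\rceil$. We take all sample sizes, as well as $N$ and $M$, to be large enough polynomials in $n/\gamma$ and $T$ that every sampling error below is $O(\gamma)$ in expectation. In particular $\E\Lambda=O(\gamma)$.

\emph{The finite instance.} Let bidder $i$'s signal be $\psi_i(v_i)$. Each of its possible values has probability at least $\kappa$. Let $\nu_i$ be its empirical law on fresh samples, and let $S_i$ be the support of $\nu_i$. If some $\nu_i$ has an atom of mass less than $\kappa/2$, we sell nothing. By a Chernoff bound, this costs $O(\gamma)$.

Otherwise we have a finite instance with $D=1$, at most $G+1$ signals per bidder, and minimum probability at least $\kappa/2$. Let $A_0$ run $A$ on random samples that have the given signals. Write $w=\sum_iw_i$. Then $\E[w(A_0)]\ge\omega-O(\gamma)$. The expected total variation distance between $\nu$ and the true law of the signals is $O(\gamma/n)$, so we may measure weighted welfare under $\nu$.

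A signal outside $S_i$ is replaced by the largest point of $S_i$ below it. If there is none, it is replaced by the smallest point of $S_i$ and the bidder is not served. This preserves monotonicity.

\emph{The candidates.} Let $B_0=A_0$, and let $B_{t+1}=B_t'$ as in Algorithm~\ref{alg:round}. Put $C_t=\sum_i\viol_i(B_t)$. Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:growth}
w(B_t)\ \ge\ w(A_0)+\eps\sum_{t'<t}C_{t'}-O(\gamma)\qquad\text{for all }t\le T .
\end{equation}
For $t<T$, define an auction $\M_t$ as follows. Draw $M$ seeds for $B_t$ and compute the lines $x_i$ as in Algorithm~\ref{alg:mech}. Choose $O^r(s)$ for a uniformly random $r$. Keep each winner $i$ with probability $\min_{s'\ge s_i}x_i(s')/x_i(s_i)$. Her winning probability becomes $\min_{s'\ge s_i}x_i(s')$, which is nondecreasing in $s_i$.

For signals $s<s'$, the coupling that exchanges mass $\kappa/2$ between them has
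\[
\langle\Pi,x_i\rangle=\tfrac\kappa2(s'-s)\big(x_i(s)-x_i(s')\big),
\]
and $s'-s\ge1/G$. So taking the minimum lowers her winning probability by at most $(2G/\kappa)\,g_i(x_i)$. As in the proof of Theorem~\ref{thm:main}, $\E[g_i(x_i)]$ exceeds $\viol_i(B_t)$ only by a sampling error. Hence the expected weighted welfare of $\M_t$ is at least
\begin{equation}\label{eq:cand}
(1-\eps)\,w(B_t)-\frac{2G}\kappa\,C_t-O(\gamma).
\end{equation}
The last candidate, $\M_T$, runs $B_T$ on a fresh draw from $\nu$ and offers each resulting winner the price $1/H$. Every bidder accepts this price. Signals are at most~1, so the expected number of winners is at least $w(B_T)$. Thus $\M_T$ is truthful, and its welfare and revenue are both at least $w(B_T)/H$.

\emph{One candidate is good.} Suppose $C_t\le\eps\kappa\,w(A_0)/(2G)$ for some $t<T$. By~\eqref{eq:growth} and~\eqref{eq:cand}, $\M_t$ has weighted welfare at least $(1-2\eps)\,w(A_0)-O(\gamma)$. With Myerson's payments, the same bound holds for its objective.

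If there is no such $t$, then~\eqref{eq:growth} and the choice of $T$ give $w(B_T)\ge H\,w(A_0)-O(\gamma)$. In that case $\M_T$ has objective at least $w(A_0)-O(\gamma)$.

We estimate the objective of all $T+1$ candidates on fresh samples and keep the best. By~\eqref{eq:bench}, its expected objective is at least $(1-2\eps)^2\ge1-4\eps$ times the benchmark, minus $O(\gamma)$. Rescale $\gamma$. The running time is $(N+1)^T$ times a polynomial in $n/\gamma$ and $T$, which is $(n/\gamma)^{\poly(H/(\eps\kappa))}$.
\end{proof}

\end{document}
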